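\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\ran}{ran}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sc}{\mathfrak{S}}

\begin{document}

\title{Extremality of the uniform magnetic field for the Pauli operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, among all smooth periodic magnetic fields in two or three dimensions with a prescribed mean, the uniform field minimises the heat trace per unit volume of the Pauli operator. This holds at every temperature and every field strength, and extends to non-abelian gauge fields on tori. As a consequence, at fixed flux the uniform field minimises the energy of the Dirac vacuum and maximises the fermion determinant. In the plane we also settle the corresponding question for Riesz means of order $\gamma>0$: the uniform field is optimal at all fluxes if and only if $\gamma\ge3$.
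\end{abstract}

\maketitle

\section{Introduction}

A magnetic field acts on an electron in two competing ways: the orbital motion raises the energy, while the coupling to the spin lowers it. Both effects are contained in the Pauli operator
\begin{equation}\label{eq:Pauli}
P=\bigl(\sigma\cdot(-i\nabla-A)\bigr)^2=(-i\nabla-A)^2-\sigma\cdot B,\qquad B=\curl A,
\end{equation}
in $L^2(\R^d;\C^2)$, $d=2,3$. For a periodic field $B$, let $Z_B(t)$ denote the trace of $e^{-tP}$ per unit volume. This is the partition function of one electron at the temperature $1/t$. Integrated in $t$ against positive weights, it also gives the fermion determinant and the vacuum energy of the Dirac field. For a uniform field of strength $b$ it equals
\begin{equation}\label{eq:uniform}
\mathcal Z_b(t)=\frac{2}{(4\pi t)^{d/2}}\,tb\coth tb,
\end{equation}
the expression which underlies the Euler--Heisenberg Lagrangian \cite{Schwinger}. The right hand side of \eqref{eq:uniform} increases with $b$, so in a uniform field the spin prevails.

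Hogreve, Schrader and Seiler \cite{HSS} conjectured that the spin prevails in every field, in the sense that switching on a magnetic field never decreases the heat trace. Avron and Simon \cite{AS} disproved this in the presence of an electric potential, but their example does not concern the operator \eqref{eq:Pauli}. For the latter, the closest earlier results are of two kinds. Reflection positivity on a lattice bounds the fermion determinant by its value at zero field \cite{BFS}, which is a consequence of the conjecture integrated in $t$. Index theory gives upper bounds for Dirac eigenvalues which are uniform in the field, as shown by Vafa and Witten \cite{VW}; this bounds the heat trace from below, though not with the sharp constant.

When the mean field is not zero, the natural object of comparison is the uniform field with the same flux. This is the question of stability of a uniformly magnetised Dirac vacuum against the formation of stripes, flux tubes or any other inhomogeneity. It has been studied by means of the derivative expansion \cite{CDD1} and on explicitly solvable families of profiles \cite{CDD2,DH}. In particular, Cangemi, D'Hoker and Dunne \cite{CDD2} found that within one such family, in two space dimensions, the total energy at fixed flux is least for the uniform field. The limit of slowly varying fields was treated rigorously in \cite{GLS}. There $\mathcal Z_b$ enters through the local field strength, and its convexity in $b$ suggests that the uniform field is optimal. This reasoning does not apply to fields which vary on the scale of the cyclotron radius, and we are not aware of a proof in the literature that covers general fields.

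Here we prove that the uniform field is optimal, with no assumption on the size of the field, the scale on which it varies, or the temperature. At zero mean the result reduces to the inequality of \cite{HSS} without an electric potential, in dimensions two and three.

As in \cite{VW}, the starting point is that the family of Dirac operators indexed by the quasimomentum has topological invariants. We use them in the form of two exact identities for the heat semigroup. If $z_\pm$ are the contributions to $Z_B$ of the two spin directions along the mean field, then the first identity determines $z_+-z_-$. The second evaluates a trace containing three Pauli matrices. The main step is to estimate this trace by the logarithmic mean of $z_+$ and $z_-$. It is not a consequence of H\"older's inequality alone, since in three dimensions no component of the spin is conserved.

Section~\ref{sec:prelim} fixes the notation and collects the standard facts which we use. Section~\ref{sec:fibre} passes to a family of operators on a torus, where non-abelian fields are admitted as well. The two identities are derived in Section~\ref{sec:identities}, and the trace inequality in Section~\ref{sec:inequality}. Section~\ref{sec:Riesz} deals with Riesz means in the plane. The main result, Theorem~\ref{thm:main}, is proved in Section~\ref{sec:main} together with its consequences. For ordinary magnetic fields, Theorems~\ref{thm:Riesz} and~\ref{thm:main} can be summarised as follows.

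\begin{theorem*}
Let $B$ be a smooth periodic magnetic field on $\R^d$, $d=2,3$, and let $b$ be the modulus of its mean. Then
\[
Z_B(t)\ge\frac{2}{(4\pi t)^{d/2}}\,tb\coth tb\qquad\text{for all }t>0.
\]
If the flux of $B$ is rational, equality for a single $t$ implies that $B$ is constant.

For $d=2$ and $\gamma\ge3$, the trace per unit area of $(\Lambda-P)_+^\gamma$ is likewise minimised by the uniform field, for all $\Lambda$ and $b$. For each $\gamma\in(0,3)$ this assertion is false.
\end{theorem*}

\section{Preliminaries}\label{sec:prelim}

\subsection{The heat kernel}
Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices, and put
\[
\sigma_\pm=\tfrac12(\sigma_1\pm i\sigma_2),\qquad \Pi_\pm=\sigma_\pm\sigma_\mp=\tfrac12(1\pm\sigma_3).
\]
By a magnetic field on $\R^d$ we mean a bounded field $B=\curl A$ with a smooth real potential $A$. For $d=2$ we write it as $(0,0,B_3)$. The diagonal of the heat kernel of \eqref{eq:Pauli} is given by the Feynman--Kac--It\^o formula
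\begin{equation}\label{eq:FKI}
k_B(t,x):=\tr e^{-tP}(x,x)=(4\pi t)^{-d/2}\,\mathbb E\bigl[e^{-i\Phi}\tr W\bigr].
\end{equation}
Here the expectation is over Brownian loops of duration $t$ based at $x$, with generator $\Delta$. The phase $\Phi$ is the Stratonovich integral of $A$ along the loop, and $W$ is the time-ordered exponential of $\sigma\cdot B$ along it. See \cite[Section 15]{SimonFI} for the scalar formula; the bounded term $\sigma\cdot B$ is included by the Dyson expansion. In particular,
\[
0\le k_B(t,x)\le2(4\pi t)^{-d/2}e^{t\|B\|_\infty}.
\]

\begin{lemma}\label{le:continuity}
Let magnetic fields $B^{(j)}$ be uniformly bounded and converge to $B$ in $C^1$ on compact sets. Then $k_{B^{(j)}}(t,x)\to k_B(t,x)$ for all $t$ and $x$.
\end{lemma}
\begin{proof}
The diagonal of the kernel is gauge invariant. In the radial gauge centred at $x$ the potentials converge in $C^1$ on compact sets, so the phases in \eqref{eq:FKI} converge in probability. The matrices $W$ are uniformly bounded and converge for every loop. Dominated convergence completes the proof.
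\end{proof}

If $B$ is periodic with respect to a lattice $\Gamma$, we denote by $Z_B(t)$ the mean of $k_B(t,\cdot)$ and by $\bar B$ the mean of $B$, and we set $b=|\bar B|$. The density of states is the measure $\nu_B$ on $[0,\infty)$ whose Laplace transform is $Z_B$. For the uniform field in the plane it equals
\begin{equation}\label{eq:Landau}
\frac{b}{2\pi}\Bigl(\delta_0+2\sum_{k\ge1}\delta_{2kb}\Bigr)\quad\text{if }b>0,\qquad \frac{d\lambda}{2\pi}\quad\text{if }b=0.
\end{equation}

\subsection{Trace ideals}
We write $\|\cdot\|_q$ for the norm of the Schatten class $\Sc_q$ and use H\"older's inequality in these classes, see \cite{SimonTI}. We also need Jensen's inequality in the following form. If $X\ge0$ is compact and $\Pi$ is an orthogonal projection, then
\begin{equation}\label{eq:Jensen}
\Tr(\Pi X\Pi)^q\le\Tr\Pi X^q\Pi,\qquad q\ge1.
\end{equation}
It follows by summing $\langle f,Xf\rangle^q\le\langle f,X^qf\rangle$ over an orthonormal basis of $\ran\Pi$ consisting of eigenvectors of $\Pi X\Pi$.

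\section{Fibre representation}\label{sec:fibre}

Let $\T=\R^d/\Gamma$, and let $E$ be a Hermitian vector bundle of rank $n$ over $\T$ with a smooth unitary connection $\nabla$. Put $\pi_k=-i\nabla_k$. The components of the field are the Hermitian endomorphisms
\[
B_1=-i[\pi_2,\pi_3],\qquad B_2=-i[\pi_3,\pi_1],\qquad B_3=-i[\pi_1,\pi_2],
\]
of which only the last is present for $d=2$. For a smooth endomorphism $F$ of $E$ we write $\bar F=(n|\T|)^{-1}\int_\T\tr F\,dx$, and as before $b=|\bar B|$. A rotation of the coordinates (for $d=2$, a reflection), accompanied by a unitary transformation of $\C^2$, allows us to assume throughout that
\[
\bar B=(0,0,b).
\]

For a quasimomentum $p\in\R^d$ consider the self-adjoint operators
\[
D(p)=\sum_{k=1}^d\sigma_k(\pi_k+p_k),\qquad H(p)=\sum_{k=1}^d(\pi_k+p_k)^2,\qquad P(p)=D(p)^2=H(p)-\sigma\cdot B
\]
in $L^2(\T;E)\otimes\C^2$. By ellipticity, $(D(p)\pm im)^{-1}\in\Sc_4$ for $m>0$. A shift of $p$ by a vector $q$ of the dual lattice $\Gamma^*$ amounts to conjugation by $e^{iq\cdot x}$, which commutes with the Pauli matrices. All traces below are therefore functions on $\T^*=\R^d/\Gamma^*$. We set
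\[
\tau(X)=\frac1{n|\T||\T^*|}\int_{\T^*}\Tr X(p)\,dp,\qquad K=K(t,p)=e^{-tP(p)},\qquad Z_B(t)=\tau(K).
\]

We say that a periodic magnetic field on $\R^d$ has \emph{rational flux} if its flux through every parallelogram of periods belongs to $2\pi\mathbb Q$. After passing to a sublattice, such a field is the curvature of a line bundle over $\T$. The magnetic Bloch--Floquet transform then represents the operator \eqref{eq:Pauli} as the direct integral of the $P(p)$, so the two definitions of $Z_B$ agree. Any periodic field acquires a non-zero rational flux after the addition of a suitable, arbitrarily small, constant field.

The only analytic information which we need about the connection is the leading term of the heat kernel expansion \cite[Chapter 2]{BGV}: for a smooth endomorphism $F$ of $E$,
\begin{equation}\label{eq:Weyl}
\tau\bigl(Fe^{-tH}\bigr)=2(4\pi t)^{-d/2}\bigl(\bar F+o(1)\bigr),\qquad t\to0.
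\end{equation}

\section{Two trace identities}\label{sec:identities}

Let $d=3$. The next two lemmas compute the integrals of the components of degrees one and three of the Chern character of the family $D(p)$. They belong to the index theory of families, see \cite{Quillen,BF}. We give direct proofs, which also fix the constants.

We shall use the Dyson expansion of $K^s=e^{-st(H-V)}$, $0<s\le1$, in powers of the bounded operator $V=\sigma\cdot B$. By H\"older's inequality, its $j$th term is bounded in $\Sc_{1/s}$ by
\begin{equation}\label{eq:Dyson}
\frac{(st\|V\|)^j}{j!}\,\bigl(\Tr e^{-tH}\bigr)^s.
\end{equation}

\begin{lemma}\label{le:first}
For all $t>0$ one has $\tau(\sigma_3K)=2tb\,(4\pi t)^{-3/2}$.
\end{lemma}
\begin{proof}
Since $\partial D/\partial p_3=\sigma_3$, Duhamel's formula gives
\[
\frac{\partial}{\partial p_3}\Tr\bigl(De^{-tD^2}\bigr)=\Tr\bigl(\sigma_3(1-2tD^2)e^{-tD^2}\bigr)=2t^{1/2}\frac{\partial}{\partial t}\bigl(t^{1/2}\Tr\sigma_3K\bigr).
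\]
The left hand side has zero mean over $\T^*$, and so $t^{1/2}\tau(\sigma_3K)$ does not depend on $t$. The operator $H$ acts trivially on $\C^2$. Hence \eqref{eq:Dyson} and \eqref{eq:Weyl} yield, as $t\to0$,
\[
\tau(\sigma_3K)=t\,\tau\bigl(B_3e^{-tH}\bigr)+O(t^{1/2})=2t(4\pi t)^{-3/2}\bigl(b+o(1)\bigr).\qedhere
\]
\end{proof}

Let $\Sigma$ be the set of triples of positive numbers $(r,r',s)$ with $r+r'+s=1$, equipped with the measure $dr\,ds$, of total mass $1/2$. Denoting by $\epsilon_{jkl}$ the antisymmetric symbol and summing over repeated indices, define
\begin{equation}\label{eq:C}
C(t)=\frac1{3i}\int_\Sigma\epsilon_{jkl}\,\tau\bigl(K^r\sigma_jK^{r'}\sigma_kK^s\sigma_l\bigr)\,dr\,ds.
\end{equation}
By H\"older's inequality, each of the traces here is at most $Z_B(t)$ in modulus.

\begin{lemma}\label{le:second}
For all $t>0$ one has $C(t)=2(4\pi t)^{-3/2}$.
\end{lemma}
\begin{proof}
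For $m>0$ let $R=(P+m^2)^{-1}$ and $U=(D-im)(D+im)^{-1}$. Writing $\partial_j=\partial/\partial p_j$ and $\partial_0=\partial/\partial m$, put
\[
\theta_j=U^{-1}\partial_jU=2im(D-im)^{-1}\sigma_j(D+im)^{-1},\qquad \theta_0=U^{-1}\partial_0U.
\]
The operators $\theta_1,\theta_2,\theta_3$ are smooth functions of $(p,m)$ with values in $\Sc_2$, and $\theta_0$ is smooth in the operator norm. Taking $tr$, $tr'$, $ts$ as the variables of integration, we find
\begin{equation}\label{eq:Laplace}
\int_0^\infty t^2C(t)e^{-m^2t}\,dt=\frac{\epsilon_{jkl}}{3i}\,\tau(R\sigma_jR\sigma_kR\sigma_l)=\frac{\epsilon_{jkl}}{24m^3}\,\tau(\theta_j\theta_k\theta_l).
\end{equation}

We claim that $\epsilon_{jkl}\tau(\theta_j\theta_k\theta_l)$ is independent of $m$. Indeed, $\partial_0\theta_j=\partial_j\theta_0+[\theta_j,\theta_0]$, and
\[
\epsilon_{jkl}\Tr\bigl([\theta_j,\theta_0]\theta_k\theta_l\bigr)=0
\]
by cyclicity of the trace. Moreover, $\epsilon_{jkl}\theta_k\theta_l=-\epsilon_{jkl}\partial_k\theta_l$, whence $\epsilon_{jkl}\partial_j(\theta_k\theta_l)=0$. Therefore
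\[
\partial_0\,\epsilon_{jkl}\Tr(\theta_j\theta_k\theta_l)=3\epsilon_{jkl}\Tr\bigl((\partial_j\theta_0)\theta_k\theta_l\bigr)=3\epsilon_{jkl}\,\partial_j\Tr(\theta_0\theta_k\theta_l),
\]
and the last expression has zero mean over $\T^*$.

Thus \eqref{eq:Laplace} is a constant multiple of $m^{-3}$. Since $C$ is continuous, uniqueness for the Laplace transform shows that $C(t)$ is a constant multiple of $t^{-3/2}$. To find the constant, let $t\to0$. By \eqref{eq:Dyson}, replacing $K$ with $e^{-tH}$ in \eqref{eq:C} produces an error $O(t^{-1/2})$. As $\epsilon_{jkl}\sigma_j\sigma_k\sigma_l=6i$, we obtain $C(t)=\tau(e^{-tH})+O(t^{-1/2})$, and it remains to apply \eqref{eq:Weyl}.
\end{proof}

The measure on $\Sigma$ is invariant under cyclic permutations, so the three possible positions of $\sigma_3$ in \eqref{eq:C} contribute equally. Using also
\[
\sigma_1X\sigma_2-\sigma_2X\sigma_1=2i(\sigma_+X\sigma_--\sigma_-X\sigma_+),
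\]
we rewrite Lemma~\ref{le:second} in the form
\begin{equation}\label{eq:second}
\sum_\pm\int_\Sigma\tau\bigl(K^r(\pm\sigma_3)K^{r'}\sigma_\pm K^s\sigma_\mp\bigr)\,dr\,ds=(4\pi t)^{-3/2}.
\end{equation}

\section{A trace inequality}\label{sec:inequality}

The traces in \eqref{eq:second} will be estimated by the following proposition. Its point is that the right hand side contains $\Tr\Pi K$ rather than $\Tr K$, although $K$ need not commute with $\Pi$.

\begin{proposition}\label{prop:trace}
Let $\Pi$ be an orthogonal projection in a separable Hilbert space, and let $S=2\Pi-1$. Let $K\ge0$ and $Y\ge0$ be trace class operators such that $\ker K=\{0\}$ and $Y=\Pi Y\Pi$. Then for $(r,r',s)\in\Sigma$
\begin{equation}\label{eq:trace}
\re\Tr\bigl(K^rSK^{r'}Y^s\bigr)\le(1-s)\Tr\Pi K+s\Tr Y.
\end{equation}
If $s<1/2$, equality in \eqref{eq:trace} implies $K\Pi=Y$.
\end{proposition}
\begin{proof}
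1) \emph{The case $s\ge1/2$.} Here $r,r'\le1/2$, so by \eqref{eq:Jensen}
\[
\|\Pi K^r\|_{1/r}^{1/r}=\Tr\bigl(\Pi K^{2r}\Pi\bigr)^{1/(2r)}\le\Tr\Pi K,
\]
and the same holds for $r'$. Since $Y^s=\Pi Y^s\Pi$ and $\|S\|=1$, the left hand side of \eqref{eq:trace} does not exceed
\[
\|\Pi K^r\|_{1/r}\,\|K^{r'}\Pi\|_{1/r'}\,\|Y^s\|_{1/s}\le(\Tr\Pi K)^{1-s}(\Tr Y)^s.
\]
The inequality of the arithmetic and geometric means gives \eqref{eq:trace}.

\smallskip
2) \emph{The case $s<1/2$.} Let $e_j$ be an orthonormal basis of eigenvectors of $K$, with eigenvalues $k_1\ge k_2\ge\dots>0$. Put $X=Y^s$ and denote matrix elements in this basis by subscripts. The series below converge absolutely, because $k_j^rk_l^{r'}\le k_j^{1-s}+k_l^{1-s}$ and
\[
\sum_{j,l}k_j^{1-s}|S_{jl}||X_{lj}|\le\sum_jk_j^{1-s}\|Xe_j\|\le(\Tr K)^{1/2}\bigl(\Tr K^{1-2s}Y^{2s}\bigr)^{1/2}<\infty.
\]
The numbers $\re(S_{jl}X_{lj})$ are symmetric in $j$ and $l$, and
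\[
k_j^rk_l^{r'}+k_j^{r'}k_l^r=k_j^{1-s}+k_l^{1-s}-d_{jl},\qquad d_{jl}:=(k_j^r-k_l^r)(k_j^{r'}-k_l^{r'}).
\]
Since $SX=X$, and $S_{jl}=2\Pi_{jl}$ for $j\ne l$, it follows that
\begin{equation}\label{eq:skew}
\re\Tr\bigl(K^rSK^{r'}X\bigr)=\Tr K^{1-s}X-2\sum_{j<l}d_{jl}\re\bigl(\Pi_{jl}X_{lj}\bigr).
\end{equation}
The last sum is a polarised form of the Wigner--Yanase--Dyson skew information (see \cite{Lieb}), and it has no definite sign.

We estimate each of its terms by means of the larger of the two eigenvalues. For $j<l$ one has $0\le d_{jl}\le k_j^{1-s}$. The inequality $-2\re(\bar uv)\le\frac12|u-v|^2$, applied to $u=k_j^s\Pi_{lj}$ and $v=X_{lj}$, then gives
\[
-2d_{jl}\re\bigl(\Pi_{jl}X_{lj}\bigr)\le\tfrac12k_j^{1-2s}\bigl|X_{lj}-k_j^s\Pi_{lj}\bigr|^2.
\]
Summing the right hand side over all $j$ and $l$ and using $\Pi X=X\Pi=X$, we obtain
\[
\tfrac12\sum_jk_j^{1-2s}\bigl\|(X-k_j^s\Pi)e_j\bigr\|^2=\tfrac12\Tr K^{1-2s}X^2-\Tr K^{1-s}X+\tfrac12\Tr\Pi K.
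\]
The middle term cancels the first term on the right of \eqref{eq:skew}. Hence
\begin{equation}\label{eq:half}
\re\Tr\bigl(K^rSK^{r'}Y^s\bigr)\le\tfrac12\Tr K^{1-2s}Y^{2s}+\tfrac12\Tr\Pi K.
\end{equation}

Finally, let $f_i$ be an orthonormal basis of $\ran\Pi$ with $Yf_i=y_if_i$. As $0<2s<1$,
\begin{align*}
\Tr K^{1-2s}Y^{2s}=\sum_{i,j}|\langle e_j,f_i\rangle|^2k_j^{1-2s}y_i^{2s}
&\le\sum_{i,j}|\langle e_j,f_i\rangle|^2\bigl((1-2s)k_j+2sy_i\bigr)\\
&=(1-2s)\Tr\Pi K+2s\Tr Y.
\end{align*}
Together with \eqref{eq:half} this proves \eqref{eq:trace}. Equality requires $k_j=y_i$ whenever $\langle e_j,f_i\rangle\ne0$. Then $Kf_i=y_if_i$ for all $i$, that is, $K\Pi=Y$.
\end{proof}

\section{Riesz means in the plane}\label{sec:Riesz}

In this section $d=2$. Here $\sigma_3$ is conserved, and the identities of Section~\ref{sec:identities} can be used without Proposition~\ref{prop:trace}. Let $\mathsf E$ be the spectral measure of $P(p)$, and define
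\[
\nu_\pm(I)=\tau\bigl(\Pi_\pm\mathsf E(I)\bigr),\qquad \mu(I\times J)=\tau\bigl(\mathsf E(I)\sigma_+\mathsf E(J)\sigma_-\bigr).
\]
Since $\sigma_-=\sigma_+^*$, the measure $\mu$ on $[0,\infty)^2$ is positive. Its marginals are $\nu_+$ and $\nu_-$, and $\nu_B=\nu_++\nu_-$. For $r\in\R$ we introduce the averaging operator
\[
(M_rg)(\lambda)=\frac12\int_{-1}^1g(\lambda+ru)\,du.
\]

\begin{lemma}\label{le:planar}
One has $\nu_+=\nu_-+\frac b{2\pi}\delta_0$, and for every continuous $g\ge0$
\begin{equation}\label{eq:planar}
\iint\bigl(M_{(y-x)/2}\,g\bigr)\Bigl(\frac{x+y}2\Bigr)\,d\mu(x,y)=\frac1{4\pi}\int_0^\infty g(\lambda)\,d\lambda.
\end{equation}
\end{lemma}
\begin{proof}
Pull the bundle back to the product of $\T$ with a circle. The heat operator becomes $K\otimes e^{-t(\pi_3+p_3)^2}$, and in all the traces of Section~\ref{sec:identities} the second factor contributes $(4\pi t)^{-1/2}$. Lemma~\ref{le:first} thus gives $\tau(\sigma_3K)=b/(2\pi)$. Further, $K$ commutes with $\sigma_3$, and $\pm\sigma_3\sigma_\pm=\sigma_\pm$. Hence the integrands in \eqref{eq:second} do not depend on $r$, and integration in $r$ produces the factor $1-s$. Replacing $s$ by $1-s$ in the term with the lower sign, we obtain
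\[
\int_0^1\tau\bigl(K^{1-s}\sigma_+K^s\sigma_-\bigr)\,ds=\frac1{4\pi t}.
\]
This is \eqref{eq:planar} for $g(\lambda)=e^{-t\lambda}$. Both claims now follow from uniqueness for the Laplace transform of positive measures.
\end{proof}

\begin{proposition}\label{prop:planar}
Let $b>0$, let $g$ be a convex function on $\R$ vanishing for large $\lambda$, and let $f=M_b^2g$. Then
\[
\int f\,d\nu_B\ge\frac b{2\pi}\Bigl(f(0)+2\sum_{k\ge1}f(2kb)\Bigr).
\]
\end{proposition}
\begin{proof}
Put $w=M_bg$. We first check that
\begin{equation}\label{eq:order}
(\ell-b)\bigl(M_\ell g-M_{\ell-b}w\bigr)\ge0,\qquad\ell\in\R.
\end{equation}
If $\ell\ge b$, then $(\ell-b)u+bv$ is a convex combination of $\ell u$ and $\ell v$ with fixed weights, so $M_{\ell-b}M_bg\le M_\ell g$. For $\ell<b$ we use that the operators $M_r$ commute and preserve convexity, and that $M_rg$ is an increasing function of $|r|$. Hence $M_{\ell-b}M_bg\ge M_{\max(b,\,b-\ell)}\,g\ge M_\ell g$, and \eqref{eq:order} is proved.

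Define
\[
\Phi_+(\lambda)=\int_\lambda^\infty g-\int_{\lambda+b}^\infty w,\qquad \Phi_-(\lambda)=\int_{\lambda-b}^\infty w-\int_\lambda^\infty g,
\]
so that $\Phi_++\Phi_-=2bf$. For $\ell=(y-x)/2$ and $\lambda=(x+y)/2$, inequality \eqref{eq:order} gives
\[
\Phi_+(x)+\Phi_-(y)=\int_x^yg-\int_{x+b}^{y-b}w=2\ell\,M_\ell g(\lambda)-2(\ell-b)M_{\ell-b}w(\lambda)\ge2b\,M_\ell g(\lambda).
\]
We integrate this against $\mu$. By Lemma~\ref{le:planar},
\[
2b\int f\,d\nu_-+\frac b{2\pi}\Phi_+(0)\ge\frac b{2\pi}\int_0^\infty g.
\]
Inserting the value of $\Phi_+(0)$, we arrive at
\[
\int f\,d\nu_-\ge\frac1{4\pi}\int_b^\infty w=\frac b{2\pi}\sum_{k\ge1}f(2kb).
\]
It remains to recall that $\nu_B=2\nu_-+\frac b{2\pi}\delta_0$.
\end{proof}

Write $R_B^\gamma(\Lambda)=\int(\Lambda-\lambda)_+^\gamma\,d\nu_B(\lambda)$, and let $\mathcal R_b^\gamma(\Lambda)$ be the same integral against the measure \eqref{eq:Landau}.

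\begin{theorem}\label{thm:Riesz}
Let $\gamma>0$. The inequality $R_B^\gamma(\Lambda)\ge\mathcal R_b^\gamma(\Lambda)$ holds for all periodic magnetic fields on $\R^2$ and all $\Lambda>0$ if and only if $\gamma\ge3$.
\end{theorem}
\begin{proof}
Let $\gamma\ge3$ and $f(\lambda)=(\Lambda-\lambda)_+^\gamma$. Suppose first that the flux is rational and $b>0$. Since $f''$ is convex, so is the locally finite sum
\[
g(\lambda)=4b^2\sum_{k\ge1}kf''(\lambda+2kb).
\]
One has
\[
(M_b^2g)''(\lambda)=\frac{g(\lambda+2b)-2g(\lambda)+g(\lambda-2b)}{4b^2}=f''(\lambda).
\]
Both $f$ and $M_b^2g$ vanish for large $\lambda$, so they coincide, and Proposition~\ref{prop:planar} applies. For a general $B$, add constant fields tending to zero which make the flux rational and non-zero. By Lemma~\ref{le:continuity} the heat traces converge. By the continuity theorem for Laplace transforms the densities of states converge vaguely, and the inequality passes to the limit.

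Now let $0<\gamma<3$ and $\Lambda=1$. For $1/4<b<1/2$,
\[
\mathcal R_b^\gamma(1)=\frac b{2\pi}\bigl(1+2(1-2b)^\gamma\bigr),\qquad \frac{\partial^2}{\partial b^2}\mathcal R_b^\gamma(1)=\frac{4\gamma}\pi(1-2b)^{\gamma-2}\bigl((\gamma+1)b-1\bigr).
\]
As $1/(\gamma+1)>1/4$, this function is strictly concave on some interval $[b-\varepsilon,b+\varepsilon]$. Consider the field $b+\varepsilon\cos(2\pi x_1/L)$, whose mean is $b$. Applying Lemma~\ref{le:continuity} to its translates, and then the continuity theorem, we obtain as $L\to\infty$
\[
R_B^\gamma(1)\to\frac1{2\pi}\int_0^{2\pi}\mathcal R^\gamma_{b+\varepsilon\cos\varphi}(1)\,d\varphi<\mathcal R_b^\gamma(1).\qedhere
\]
\end{proof}

\section{Extremality of the uniform field}\label{sec:main}

We now combine the results of Sections~\ref{sec:identities} and~\ref{sec:inequality}.

\begin{theorem}\label{thm:main}
Let $d\in\{2,3\}$. For every smooth unitary connection on a Hermitian vector bundle over $\T$, and for every periodic magnetic field on $\R^d$,
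\begin{equation}\label{eq:main}
Z_B(t)\ge\mathcal Z_b(t)=\frac2{(4\pi t)^{d/2}}\,tb\coth tb,\qquad t>0.
\end{equation}
For a connection over $\T$, and so for a field with rational flux, equality at a given $t$ holds if and only if $B(x)=\bar B\,\mathrm{Id}$ for all $x$.
\end{theorem}
\begin{proof}
By Lemma~\ref{le:continuity} it suffices to consider connections over $\T$. Taking the product with a circle multiplies both sides of \eqref{eq:main} by $(4\pi t)^{-1/2}$, so we may assume that $d=3$. Fix $t$ and put
\[
z_\pm=\tau(\Pi_\pm K)>0,\qquad z_0=(4\pi t)^{-3/2},\qquad c=z_+/z_-.
\]

For $(r,r',s)\in\Sigma$ and each $p$, we apply Proposition~\ref{prop:trace} with
\[
\Pi=\Pi_+,\qquad S=\sigma_3,\qquad Y=c\,(\sigma_+K^s\sigma_-)^{1/s}.
\]
Since $\sigma_+K^s\sigma_-=\sigma_1\Pi_-K^s\Pi_-\sigma_1$, inequality \eqref{eq:Jensen} gives $\Tr Y\le c\Tr\Pi_-K$. After averaging over $p$ we obtain
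\begin{equation}\label{eq:term}
\re\tau\bigl(K^r\sigma_3K^{r'}\sigma_+K^s\sigma_-\bigr)\le c^{-s}\bigl((1-s)z_++scz_-\bigr)=z_+^{1-s}z_-^s.
\end{equation}
In the same way, taking $\Pi=\Pi_-$ and $S=-\sigma_3$, we bound the real part of the other trace in \eqref{eq:second} by $z_-^{1-s}z_+^s$. Therefore
\begin{equation}\label{eq:logmean}
z_0\le\int_0^1(1-s)\bigl(z_+^{1-s}z_-^s+z_-^{1-s}z_+^s\bigr)\,ds=\int_0^1z_+^{1-s}z_-^s\,ds.
\end{equation}

Write $z_\pm=ze^{\pm\xi}$. Lemma~\ref{le:first} and \eqref{eq:logmean} take the form
\[
z\sinh\xi=tb\,z_0,\qquad z\,\frac{\sinh\xi}{\xi}\ge z_0.
\]
If $b=0$, then $\xi=0$ and $Z_B(t)=2z\ge2z_0$. If $b>0$, then $0<\xi\le tb$, and
\[
Z_B(t)=2z\cosh\xi=2z_0\,tb\coth\xi\ge2z_0\,tb\coth tb.
\]
This proves \eqref{eq:main}.

Suppose that equality holds in \eqref{eq:main}. In both cases it then holds in \eqref{eq:logmean}, and hence in \eqref{eq:term} for almost all points of $\Sigma$. So \eqref{eq:trace} is an equality for some $p$ and some $s<1/2$, and Proposition~\ref{prop:trace} gives $K\Pi_+=Y$ at this $p$. Since $Y$ is self-adjoint, $K$ commutes with $\sigma_3$. The same is then true of $P(p)$, which means that $B_1=B_2=0$. Now $K\Pi_+=Y$ reads
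\[
e^{-t(H(p)-B_3)}=c\,e^{-t(H(p)+B_3)},
\]
whence $2tB_3=(\log c)\,\mathrm{Id}$.

Conversely, let $B=\bar B\,\mathrm{Id}$. If $b>0$, then $\xi=tb$ and equality holds. If $b=0$, then $K$ commutes with the Pauli matrices, and $Z_B(t)=C(t)=2z_0$.
\end{proof}

The theorem also covers local perturbations of a uniform field. When the latter vanishes, the next statement is the paramagnetic inequality of \cite{HSS} without an electric potential.

\begin{corollary}\label{cor:local}
Let $d\in\{2,3\}$, let $B_0$ be constant, and let $B=B_0+\curl a$ with $a\in C_0^\infty(\R^d;\R^d)$. Then
\[
\int_{\R^d}\bigl(k_B(t,x)-k_{B_0}(t,x)\bigr)\,dx\ge0,\qquad t>0.
\]
\end{corollary}
\begin{proof}
By \eqref{eq:FKI}, the integrand has Gaussian decay in the distance from the support of $a$. The periodic field $B^{(L)}=B_0+\sum_{j\in\mathbb Z^d}\curl a(\cdot-Lj)$ has the mean $B_0$. Theorem~\ref{thm:main} shows that the integral of $k_{B^{(L)}}-k_{B_0}$ over the cube $[-L/2,L/2]^d$ is non-negative. For large $L$ and $x$ in this cube, only loops which travel the distance $L/4$ distinguish $B^{(L)}$ from $B$ in \eqref{eq:FKI}. Thus $k_{B^{(L)}}-k_B=O(e^{-\kappa L^2})$ on the cube with some $\kappa=\kappa(t)>0$, and we let $L\to\infty$.
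\end{proof}

Finally, for a positive measurable weight $\omega$ on $(0,\infty)$ and a periodic field $B$, put
\[
\mathcal E_\omega(B)=\int_0^\infty\bigl(Z_B(t)-\mathcal Z_0(t)\bigr)\,\omega(t)\,dt\in[0,\infty].
\]
In the proper time representation \cite{Schwinger} the following quantities, taken per unit volume and relative to zero field, are of this form.
\begin{itemize}
\item[(a)] The vacuum energy $-\frac12\Tr\sqrt{P+m^2}$ of a Dirac field of mass $m\ge0$ in two space dimensions. Here $\omega(t)=(4\sqrt\pi)^{-1}t^{-3/2}e^{-m^2t}$.
\item[(b)] The Euclidean effective action $-\frac12\log\det(P+m^2)$, for $m>0$ and $d=2,3$. Here $\omega(t)=(2t)^{-1}e^{-m^2t}$.
\item[(c)] The Pauli--Villars regularised vacuum energy in three space dimensions, cf.~\cite{GLS}. Here
\[
\omega(t)=(2\sqrt\pi)^{-1}t^{-3/2}\sum_{j=0}^2c_je^{-m_j^2t},
\]
where $0<m_0<m_1<m_2$, $c_0=1$ and $\sum c_j=\sum c_jm_j^2=0$. This weight is positive by the strict convexity of the exponential.
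\end{itemize}
By \eqref{eq:uniform}, in all three cases the integral is finite for a uniform field. Integrating \eqref{eq:main}, we obtain the stability of the uniformly magnetised vacuum discussed in the Introduction.

\begin{corollary}\label{cor:vacuum}
For every periodic magnetic field on $\R^d$, $d\in\{2,3\}$, one has $\mathcal E_\omega(B)\ge\mathcal E_\omega(\bar B)$. In the cases {\rm(a)--(c)} the inequality is strict if $B$ has rational flux and is not constant.
\end{corollary}

\begin{remark}
1. The Maxwell energy is also minimised by the uniform field at fixed mean, so it can be added to $\mathcal E_\omega$ with any non-negative coefficient. In the case (c) this coefficient is the bare one. We claim nothing about the energy obtained by renormalising the charge and then removing the cut-off.

2. By Bernstein's theorem, \eqref{eq:main} implies that the uniform field minimises $\int f\,d\nu_B$ for every completely monotone function $f$ on $[0,\infty)$. For Riesz means in three dimensions, adding a free direction to the example of Theorem~\ref{thm:Riesz} shows that the corresponding statement fails when $0<\gamma<5/2$. We do not know whether it holds for larger $\gamma$.

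3. For irrational flux we have proved the inequalities, but not the uniqueness of the minimiser.

4. The argument does not cover dimensions $d\ge4$. The analogue of \eqref{eq:second} then contains further Clifford generators between $\sigma_+$ and $\sigma_-$, whereas Proposition~\ref{prop:trace} relies on the operator in that position being the reflection $2\Pi-1$.
\end{remark}

\end{document}
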